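\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}

\title{Diagonal forms and symbols over\\ three-dimensional complete local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\begin{document}
\maketitle

\begin{abstract}
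Let $k$ be a $C_i$ field of characteristic zero. We prove that a diagonal form of degree $d$ in more than $d^{i+3}$ variables over a finite extension of $k((x,y,z))$ has a non-trivial zero. The corresponding bound holds for power series in any number of indeterminates, provided that the coefficients have normal crossings away from a curve. If $k$ is algebraically closed, the three-dimensional bound is sharp and extends to all twists of constant forms. We also bound the index of mod $\ell$ Galois cohomology classes in every degree. The proofs use changes of coordinates to descend covers and torsors to function fields over $k((t))$. Lang's question for arbitrary forms is not settled here.
\end{abstract}

\section{Introduction} \label{intro}

A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a non-trivial zero. By theorems of Lang and Nagata (\cite{Lang}, \cite{Nagata}), an extension of transcendence degree $j$ of a $C_i$ field $k$ is $C_{i+j}$. By a theorem of Greenberg \cite{Greenberg}, the field $k((t))$ is $C_{i+1}$. A question that goes back to \cite{Lang} asks whether the fraction field $k((x_1,\dots,x_n))$ of $k[[x_1,\dots,x_n]]$ is $C_{i+n}$.

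For $n=2$, Choi, Dai, Lam and Reznick \cite{CDLR} obtained the expected bound for diagonal forms. Weierstrass Preparation allows one to move the coefficients of such a form into $k((x_1))(x_2)$, where the theorems above apply. Quadratic forms and division algebras over more general two-dimensional local fields were studied in \cite{COP} and \cite{HHK}. In particular, Harbater, Hartmann and Krashen showed in \cite[Section~3]{HHK} that the elements of a finite separable extension of $k((x_1,x_2))$ come, up to $d$-th powers with $d$ invertible in $k$, from the function field of a curve over $k((t))$. For $n=3$, Weierstrass Preparation leads only to the field $k((x_1,x_2))(x_3)$, to which the classical theorems do not apply. See \cite{Hu} for work on quadratic forms in this setting.

In this paper we prove the expected bound for diagonal forms of every degree when $n=3$ and $k$ has characteristic zero. The result holds over all finite extensions of $k((x_1,x_2,x_3))$ (Theorem~\ref{diagonal}). If $k$ is algebraically closed, it holds for every form that becomes constant over an algebraic closure (Theorem~\ref{twisted}). We also obtain bounds for the index and the symbol length of Galois cohomology classes over these fields (Theorem~\ref{symbols}). For $n>3$ we prove the expected bound for diagonal forms whose coefficients have normal crossings away from a curve.

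These results fall short of a full answer to Lang's question in two respects. They do not cover forms with varying moduli, even when $n=3$, and for $n>3$ we do not remove the hypothesis on the coefficients.

Our approach is to choose the coordinates in a way that depends on the given elements, so that these become polynomials in all the coordinates but one. The tools for doing so are classical. The iteration that we use is that of Tougeron's implicit function theorem \cite{Tougeron}. That a single power series can be made polynomial in two of its variables is known from work of Mostowski and of Kucharz (\cite{Mostowski}, \cite{Kucharz}), and the three-dimensional case of Proposition~\ref{polynomial} is a version of this fact for several series at once. We then pass from elements to covers, and from covers to torsors. As in \cite{CDLR} and \cite{HHK}, the applications come from known properties of the resulting function fields.

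The paper is organized as follows. Section~\ref{coordinates} constructs the change of coordinates. Section~\ref{descent} uses it to descend finite extensions, classes modulo powers, and torsors. The applications are in Section~\ref{applications}, first to forms (Section~\ref{forms}) and then to Galois cohomology (Section~\ref{cohomology}).

\section{Changes of coordinates} \label{coordinates}

We begin by describing the families of power series that will be made polynomial.

\begin{notation} \label{notn}
Throughout, $k$ is a field of characteristic zero and $n\ge 2$. We write $S=k[[x_1,\dots,x_n]]$, with maximal ideal $\m$ and fraction field $L$. Let $p_1,\dots,p_r$ be pairwise non-associate prime elements of $S$. For a prime ideal $\q$, let $I(\q)$ be the set of indices $l$ such that $p_l\in\q$. We say that the $p_l$ are \textit{transversal at $\q$} if the gradients $\nabla p_l$, for $l\in I(\q)$, are linearly independent over the residue field of $\q$.

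The primes at which this fails form a closed subset $Z\subseteq\Spec(S)$. Namely, $Z$ is the union, over the non-empty sets of indices $I$, of the closed sets on which the $p_l$ for $l\in I$ vanish and have dependent gradients. We say that the $p_l$ are \textit{transversal outside a curve} if $\dim Z\le 1$.
\end{notation}

\begin{remark} \label{automatic}
\begin{enumerate}
\item[(a)] A derivation of $S_\q$ carries $\q^2S_\q$ into $\q S_\q$. So if the $p_l$ are transversal at $\q$, then those that lie in $\q$ form part of a regular system of parameters of $S_\q$.
\item[(b)] If $n\le 3$, then the $p_l$ are always transversal outside a curve. Indeed, a prime of height one contains at most one $p_l$. Since the characteristic is zero, some partial derivative of $p_l$ has smaller order than $p_l$, and so is not divisible by it. Hence $Z$ has codimension at least two.
\end{enumerate}
\end{remark}

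We will modify the $p_l$ by multiplying them by units, and by applying automorphisms of $S$ that fix $x_1$. To first order, these modifications are described by the $r\times(n-1+r)$ matrix
\[
A=\Bigl(\ \bigl(\partial p_l/\partial x_j\bigr)_{1\le l\le r,\ 2\le j\le n}\ \Big|\ \operatorname{diag}(p_1,\dots,p_r)\ \Bigr).
\]
Let $M$ be its cokernel, and let $\fa=\m\cap\operatorname{Ann}(M)$.

\begin{lemma} \label{general_coordinate}
Suppose that $p_1,\dots,p_r$ are transversal outside a curve. Then after a $k$-linear change of coordinates, the ideal $\fa+(x_1)$ is $\m$-primary.
\end{lemma}

\begin{proof}
For a non-empty set of indices $I$, let $W_I$ be the complement of $Z\cup\{\m\}$ in the subscheme defined by the $p_l$ for $l\in I$. By Remark~\ref{automatic}(a), each generic point of $W_I$ has height $|I|$. The gradients $\nabla p_l$, for $l\in I$, span a subbundle of rank $|I|$ of the trivial bundle of rank $n$ on $W_I$. Let $C_I\subset\PP^{n-1}_S$ be the associated projective bundle. At each generic point of $C_I$, the local ring of $\PP^{n-1}_S$ has dimension $|I|+(n-|I|)=n$.

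The local ring at the generic point of the closed fiber $\PP^{n-1}_k$ also has dimension $n$, and this point does not lie in $C_I$. So it does not lie in the closure $\overline C_I$ either. Thus $\overline C_I$ meets the closed fiber in a proper closed subset.

Since $k$ is infinite, we may choose $\lambda\in\PP^{n-1}(k)$ outside all the $\overline C_I$. We may also require that the linear form $\sum\lambda_jx_j$ vanish on no one-dimensional component of $Z$, because each such component excludes only a proper linear subspace. Change coordinates so that this linear form is $x_1$. The constant section of $\PP^{n-1}_S$ given by $\lambda$ is a local scheme whose closed point is not in $\overline C_I$. Hence the section is disjoint from $\overline C_I$.

Now let $\q$ be a prime outside $Z\cup\{\m\}$. By what was just shown, $\nabla x_1$ and the $\nabla p_l$ for $l\in I(\q)$ are linearly independent modulo $\q$. So the rows of the left block of $A$ that are indexed by $I(\q)$ are independent modulo $\q$. For the remaining rows, the entry $p_l$ in the right block is a unit at $\q$. Therefore $A$ has rank $r$ at $\q$, and the support of $M$ is contained in $Z\cup\{\m\}$. By the choice of $x_1$, this set meets the locus $x_1=0$ only in $\m$.
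\end{proof}

\begin{prop} \label{polynomial}
Suppose that $p_1,\dots,p_r$ are transversal outside a curve. Then there is a regular system of parameters $t,y_2,\dots,y_n$ of $S$ such that each $p_l$ is the product of a unit of $S$ and an element of $k[[t]][y_2,\dots,y_n]$.
\end{prop}

\begin{proof}
Choose coordinates as in Lemma~\ref{general_coordinate}, and write $t=x_1$ and $T=k[[t]]$. The ring $S/(\fa^3,t)$ has finite length, so it is spanned over $k$ by finitely many monomials in $x_2,\dots,x_n$. Since $T$ is complete and $S/\fa^3$ is $t$-adically separated, the same monomials generate $S/\fa^3$ as a $T$-module. Hence there are polynomials $q_l\in T[x_2,\dots,x_n]$ with $q_l\equiv p_l$ modulo $\fa^3$. Write $p=(p_l)$ and $q=(q_l)$.

For $w=(\eta_2,\dots,\eta_n,\epsilon_1,\dots,\epsilon_r)$ with entries in $\m$, define $G(w)\in S^r$ by
\[
G(w)_l=(1+\epsilon_l)\,p_l(t,x_2+\eta_2,\dots,x_n+\eta_n).
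\]
Then $G(w)=p+Aw+H(w)$, where $H$ is a vector of power series in $w$ over $S$ whose terms all have degree at least two. We claim that $G(w)=q$ for some $w$ with entries in $\fa^2$.

Suppose that $w$ has entries in $\fa^2$ and that $G(w)\equiv q$ modulo $\fa^{j+1}$, where $j\ge2$. This holds for $w=0$ and $j=2$. Since $\fa S^r$ is contained in the image of $A$, there is a vector $\delta$ with entries in $\fa^j$ such that $A\delta=q-G(w)$. Every term of $H(w+\delta)-H(w)$ is divisible by an entry of $\delta$ times a further entry of $w$ or $\delta$. Thus
\[
G(w+\delta)-q=H(w+\delta)-H(w)\equiv0\pmod{\fa^{j+2}}.
\]
Repeating this step gives a convergent sequence, and its limit satisfies the claim.

Since the $\eta_j$ lie in $\m^2$, there is a continuous $T$-automorphism $\phi$ of $S$ with $\phi(x_j)=x_j+\eta_j$. It satisfies $\phi(p_l)=(1+\epsilon_l)^{-1}q_l$. So if $y_j=\phi^{-1}(x_j)$, then $p_l$ is a unit multiple of $q_l(y_2,\dots,y_n)$.
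\end{proof}

\begin{cor} \label{powers_regular}
Let $a_1,\dots,a_N\in L^\times$, and suppose that the primes occurring in their factorizations are transversal outside a curve. Then there is a regular system of parameters $t,y_2,\dots,y_n$ with the following property. For every $d\ge1$ and every $j$, there exist $b_j\in k((t))(y_2,\dots,y_n)$ and $c_j\in L^\times$ such that $a_j=b_jc_j^d$.
\end{cor}

\begin{proof}
By Proposition~\ref{polynomial}, each $a_j$ is a unit of $S$ times an element of $k((t))(y_2,\dots,y_n)$. By Hensel's Lemma, a unit of $S$ is an element of $k^\times$ times a $d$-th power.
\end{proof}

\section{Descent of covers and torsors} \label{descent}

The proof of Corollary~\ref{powers_regular} uses unique factorization, which is not available in finite extensions of $S$. We therefore descend covers rather than elements. The following consequence of smooth base change is standard, and we include the argument for completeness.

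\begin{lemma} \label{fundamental_group}
Let $t,y_2,\dots,y_n$ be a regular system of parameters of $S$. Let $S_0\subset S$ be the henselization of $k[[t]][y_2,\dots,y_n]$ at the ideal $(t,y_2,\dots,y_n)$, and let $q\in S_0$ be non-zero. Then the natural map
\[
\pi_1\bigl(\Spec(S[1/q])\bigr)\to\pi_1\bigl(\Spec(S_0[1/q])\bigr)
\]
is an isomorphism.
\end{lemma}

\begin{proof}
The ring $S_0$ is excellent and henselian, with completion $S$. Its normalization in a finite field extension is a normal excellent local ring, so the completion of that normalization is a domain. Hence connected covers of $\Spec(S_0[1/q])$ remain connected over $S[1/q]$, and the map is surjective.

Let $\bar S_0=S_0\otimes_k\bar k$ and $\bar S=S\otimes_k\bar k$ be the strict henselizations. The map $S_0\to S$ is regular, so by Popescu's theorem \cite{Popescu} it is a filtered direct limit of smooth maps. Let $j$ be the inclusion of the locus $q\ne0$, and let $\Gamma$ be a finite group. In characteristic zero, the formation of $R^1j_*\Gamma$ commutes with smooth base change (\cite{SGA4}, Expos\'e~XVI, Corollaire~1.2). By passage to the limit, it commutes with the base change $S_0\to S$. Taking stalks at the geometric closed point, we obtain a bijection
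\[
H^1(\bar S_0[1/q],\Gamma)\to H^1(\bar S[1/q],\Gamma).
\]
So every homomorphism from $\pi_1(\Spec(\bar S[1/q]))$ to a finite group factors through $\pi_1(\Spec(\bar S_0[1/q]))$, and the map between these two groups is injective. These two groups are the kernels of the maps from the groups in the statement to $\Gal(\bar k/k)$. Injectivity follows.
\end{proof}

We call a subfield of a finite extension of $L$ \textit{standard} if it is an algebraic extension of $k((t))(y_2,\dots,y_n)$, for some regular system of parameters $t,y_2,\dots,y_n$ of $S$. By the theorems recalled at the start of the introduction, a standard subfield is $C_{i+n}$ whenever $k$ is $C_i$.

\begin{thm} \label{covers}
Let $E/L$ be a finite Galois extension, and suppose that the prime elements of $S$ that ramify in $E$ are transversal outside a curve. Let $F$ be an intermediate field. Then there are standard subfields $F_0\subseteq F$ and $E_0\subseteq E$ such that $E_0/F_0$ is Galois, the restriction map $\Gal(E/F)\to\Gal(E_0/F_0)$ is an isomorphism, and $E_0$ contains every element of $E$ that is algebraic over $k$.
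\end{thm}

\begin{proof}
Apply Proposition~\ref{polynomial} to the ramified primes, and let $q\in k[[t]][y_2,\dots,y_n]$ be the product of the resulting polynomials. By purity of the branch locus, the normalization of $S[1/q]$ in $E$ is \'etale over $S[1/q]$. By Lemma~\ref{fundamental_group}, it is induced from a Galois cover of $S_0[1/q]$ with the same group. The ring $S_0$ is algebraic over $k[[t]][y_2,\dots,y_n]$. So $E$ is generated over $L$ by elements that are algebraic over $k((t))(y_2,\dots,y_n)$.

Let $E_0$ be the algebraic closure of $k((t))(y_2,\dots,y_n)$ in $E$. It is stable under $\Gal(E/L)$, and this group acts faithfully on it because $E=LE_0$. Now take $F_0$ to be the fixed field of $\Gal(E/F)$ in $E_0$.
\end{proof}

In dimension three the hypothesis on ramification always holds, by Remark~\ref{automatic}(b). We obtain the following result, whose first part is a three-dimensional counterpart of the statement from \cite{HHK} that was recalled in the introduction.

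\begin{cor} \label{three_dim}
Let $n=3$, and let $F$ be a finite extension of $L$.
\begin{enumerate}
\item[(a)] Given $a_1,\dots,a_N\in F^\times$ and $d\ge1$, there is a standard subfield $F_0\subseteq F$ such that each $a_j$ lies in $F_0^\times F^{\times d}$.
\item[(b)] Suppose that $k$ is algebraically closed, and let $G$ be a linear algebraic group over $k$, not necessarily connected. Then every class in $H^1(F,G)$ is induced from a standard subfield of $F$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Let $E$ be a finite Galois extension of $L$ that contains $F$, the $d$-th roots of unity, and a $d$-th root of each $a_j$. Take $E_0$ and $F_0$ as in Theorem~\ref{covers}. The Kummer class of $a_j$ is given by a cocycle of $\Gal(E/F)$ with values in $\mu_d(E)$. Since $\mu_d(E)=\mu_d(E_0)$, it is also a cocycle of $\Gal(E_0/F_0)$. So the class of $a_j$ is in the image of $H^1(F_0,\mu_d)=F_0^\times/F_0^{\times d}$.

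(b) By a theorem of Chernousov, Gille and Reichstein (\cite{CGR}, Theorem~1.1), there is a finite subgroup $\Gamma\subseteq G$ such that $H^1(F',\Gamma)\to H^1(F',G)$ is surjective for every field $F'$ containing $k$. So the given class comes from a homomorphism $\Gal(E/F)\to\Gamma$, where we may take $E$ to be finite and Galois over $L$. The assertion now follows from Theorem~\ref{covers}.
\end{proof}

\begin{remark}
The subfield $F_0$ depends on the objects being descended. This is harmless in what follows, because the bounds that we use are the same for all standard subfields.
\end{remark}

\section{Applications} \label{applications}

We keep Notation~\ref{notn}, and apply the results above to forms and to Galois cohomology.

\subsection{Applications to forms} \label{forms}

For a field $F$, let $u_d(F)$ be the supremum of the integers $N$ for which some diagonal form $a_1z_1^d+\dots+a_Nz_N^d$ over $F$ has no non-trivial zero.

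\begin{thm} \label{diagonal}
Let $k$ be a $C_i$ field of characteristic zero, and let $d\ge1$.
\begin{enumerate}
\item[(a)] If $F$ is a finite extension of $k((x_1,x_2,x_3))$, then $u_d(F)\le d^{i+3}$.
\item[(b)] Let $n\ge 2$, and let $a_1,\dots,a_N$ be non-zero elements of $k((x_1,\dots,x_n))$ whose prime factors are transversal outside a curve. If $N>d^{i+n}$, then $\sum a_jz_j^d$ has a non-trivial zero over $k((x_1,\dots,x_n))$.
\end{enumerate}
\end{thm}

\begin{proof}
In (a) we may assume that the coefficients $a_j$ of the given form are non-zero. By Corollary~\ref{three_dim}(a) in the first case, and by Corollary~\ref{powers_regular} in the second, we can write $a_j=b_jc_j^d$ with all the $b_j$ in one standard subfield $F_0$. The field $F_0$ is $C_{i+n}$, where $n=3$ in case (a). So if $N>d^{i+n}$, the form $\sum b_jw_j^d$ has a non-trivial zero $(w_j)$ over $F_0$. Then $(w_j/c_j)$ is a non-trivial zero of the given form.
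\end{proof}

\begin{cor} \label{exact}
Let $R$ be a three-dimensional excellent henselian local domain whose residue field is algebraically closed of characteristic zero, and let $F$ be its fraction field. Then $u_d(F)=d^3$ for every $d\ge1$.
\end{cor}

\begin{proof}
Replacing $R$ by its normalization, we may assume that $R$ is normal. Its completion $\widehat R$ is then a domain. By Cohen's structure theorem, $\widehat R$ is finite over a subring $k[[x_1,x_2,x_3]]$, where $k$ is a coefficient field. Let $\widehat F$ be the fraction field of $\widehat R$. Theorem~\ref{diagonal}(a) gives $u_d(\widehat F)\le d^3$.

By the approximation theorem for excellent henselian local rings \cite{Popescu}, a zero in $\widehat R^N$ of a form over $R$ can be approximated arbitrarily closely by zeros in $R^N$. If the former is non-trivial, then so is any sufficiently close approximation. Hence $u_d(F)\le d^3$.

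For the opposite inequality, the local ring at a closed point of a resolution of $\Spec(R)$ is regular of dimension three. A regular system of parameters there defines a valuation $v$ of $F$ with value group $\Z^3$. Choose $d^3$ elements $a_j$ whose values represent the classes of $\Z^3/d\Z^3$. The non-zero terms of $\sum a_jz_j^d$ then have distinct values, so this form has no non-trivial zero.
\end{proof}

We say that a form over an extension $F$ of $k$ is \textit{isotrivial} if, over an algebraic closure of $F$, some invertible linear substitution transforms it into a form with coefficients in $k$. Such a form need not be diagonal or nonsingular.

\begin{thm} \label{twisted}
Let $k$ be algebraically closed of characteristic zero, and let $F$ be a finite extension of $k((x_1,x_2,x_3))$. Then every isotrivial form of degree $d$ in $N>d^3$ variables over $F$ has a non-trivial zero.
\end{thm}

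\begin{proof}
Let $f$ be the given form, and let $f_0$ be a form over $k$ to which $f$ becomes equivalent. Let $G\subseteq\GL_N$ be the stabilizer of $f_0$. By Galois descent and Hilbert's Theorem~90, the twists of $f_0$ over a field $F'\supseteq k$ are classified up to linear equivalence by $H^1(F',G)$, compatibly with field extensions. So by Corollary~\ref{three_dim}(b), $f$ is equivalent over $F$ to a form with coefficients in a standard subfield. That subfield is $C_3$, and the result follows.
\end{proof}

\begin{example}
Let $F$ be as in Theorem~\ref{twisted}. Let $E_1,\dots,E_r$ be \'etale $F$-algebras of degree $d$, let $A_1,\dots,A_s$ be central simple $F$-algebras of degree $d$, and let $a_j,b_l,c_m\in F^\times$. The form
\[
\sum_{j=1}^r a_jN_{E_j/F}(\xi_j)+\sum_{l=1}^s b_l\Nrd_{A_l}(\eta_l)+\sum_{m=1}^e c_mz_m^d
\]
is isotrivial, since over an algebraic closure its summands become products of coordinates, determinants, and $d$-th powers. So it has a non-trivial zero whenever $rd+sd^2+e>d^3$.
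\end{example}

\subsection{Applications to Galois cohomology} \label{cohomology}

Let $\ell$ be a prime, and suppose that $k$ contains a primitive $\ell$-th root of unity. We identify $\mu_\ell$ with $\Z/\ell$, and we write $H^s(-)$ for \'etale cohomology with these coefficients. A \textit{symbol} in $H^s(F)$ is a cup product $(a_1)\cup\dots\cup(a_s)$ of Kummer classes. The \textit{index} of a class is the greatest common divisor of the degrees of the finite extensions over which it vanishes. See \cite{Krashen} for the problems of bounding the index of a class and the number of symbols needed to express it.

Degree two will be handled by descent. For degree three we use the following proposition. Its proof adapts Grothendieck's argument for the unipotence of local monodromy (\cite{SGA7}, Expos\'e~I).

\begin{prop} \label{top_degree}
Let $k$ be algebraically closed of characteristic zero, and let $F$ be a finite extension of $k((x_1,x_2,x_3))$. Given finitely many classes in $H^3(F)$, there exists $g\in F^\times$ such that all of them vanish over $F(g^{1/\ell^a})$ whenever $\ell^a\ge4$.
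\end{prop}

\begin{proof}
Let $R$ be the normalization of $S$ in $F$. Choose a non-zero element $h$ in the maximal ideal of $R$ such that $R[1/h]$ is regular and the given classes extend to $R[1/h]$. By resolution of singularities, there is a composition of blow-ups $X\to\Spec(R)$, with centers lying over the locus $h=0$, with the following properties: $X$ is regular; the reduced divisor $D$ of $h$ on $X$ has strict normal crossings; and the reduced closed fiber $X_0$ is a union of components of $D$.

There is a relatively ample divisor $-B$ supported on $D$. Let $B'=D+c\ell B$, with $c$ so large that $-B'$ is very ample. Every component of $D$ occurs in $B'$ with multiplicity congruent to $1$ modulo $\ell$. In the projective embedding of $X$ given by $-B'$, choose a hyperplane with coefficients in $k$ that is transversal to each stratum of $D$ contained in $X_0$, and let $H\subset X$ be the hyperplane section. All the closed points of $X$ lie in $X_0$, so $D+H$ has strict normal crossings. Moreover there is an element $g\in F^\times$ with divisor $B'+H$.

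Let $U=X\smallsetminus(D\cup H)=\Spec(R[1/h][1/g])$. We use the local affine Lefschetz theorem: the cohomology of an affine open subscheme of a strictly local excellent scheme of dimension $e$, with finite coefficients of invertible order, vanishes in degrees greater than $e$ (\cite{SGA4}, Expos\'e~XIX, Section~6; \cite{ILO}, Expos\'e~XV). It gives $H^4(U)=0$.

Let $U_a\to U$ be the \'etale cover obtained by adjoining an $\ell^a$-th root of $g$, and let $U_\infty$ be the inverse limit of these covers. Its Galois group over $U$ is $\Gamma\cong\Z_\ell$. Let $\gamma$ be a topological generator. We claim that
\begin{equation} \label{nilpotent}
(\gamma-1)^{s+1}=0\quad\text{on }H^s(U_\infty).
\end{equation}

To prove this, let $j:U_\infty\to X$ be the natural map, and let $\bar x$ be a geometric point of $X_0$. The inverse image of $U$ in the strict localization of $X$ at $\bar x$ is the complement of a strict normal crossings divisor. By Abhyankar's Lemma and purity, it is a $K(\pi,1)$ with $\pi\cong\widehat\Z^b$, where $b\ge1$ is the number of components through $\bar x$. The homomorphism $\pi\to\Gamma$ is given by the multiplicities of $g$ along these components. These are prime to $\ell$, so the homomorphism is surjective. Hence the stalk of $R^qj_*(\Z/\ell)$ at $\bar x$ is the degree $q$ cohomology of its kernel. Since $\pi$ is abelian, $\Gamma$ acts trivially on this stalk.

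By proper base change, the Leray spectral sequence of $j$ takes the form
\[
E_2^{p,q}=H^p\bigl(X_0,R^qj_*(\Z/\ell)|_{X_0}\bigr)\Longrightarrow H^{p+q}(U_\infty).
\]
The group $\Gamma$ acts trivially on each $E_2^{p,q}$. The resulting filtration of $H^s(U_\infty)$ has at most $s+1$ non-zero quotients, and (\ref{nilpotent}) follows.

The Hochschild--Serre spectral sequence gives exact sequences
\[
0\to H^1\bigl(\Gamma,H^{s-1}(U_\infty)\bigr)\to H^s(U)\to H^s(U_\infty)^\Gamma\to0,
\]
in which the first term is the cokernel of $\gamma-1$. Since $H^4(U)=0$, the operator $\gamma-1$ is surjective on $H^3(U_\infty)$. It is also nilpotent there by (\ref{nilpotent}), so $H^3(U_\infty)=0$. Writing $V=H^2(U_\infty)$, we may therefore identify the map $H^3(U)\to H^3(U_a)$ with the restriction map $H^1(\Gamma,V)\to H^1(\ell^a\Gamma,V)$.

If $z$ is a cocycle of $\Gamma$ with values in $V$, then
\[
z(\gamma^{\ell^a})=(1+\gamma+\dots+\gamma^{\ell^a-1})\,z(\gamma)=(\gamma-1)^{\ell^a-1}z(\gamma),
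\]
because $V$ is killed by $\ell$. By (\ref{nilpotent}), this is zero when $\ell^a\ge4$. So for such $a$, all of $H^3(U)$ vanishes on $U_a$.
\end{proof}

\begin{thm} \label{symbols}
Let $k$ be a field of characteristic zero that contains a primitive $\ell$-th root of unity, and let $F$ be a finite extension of $k((x_1,x_2,x_3))$.
\begin{enumerate}
\item[(a)] If $k$ is $C_i$, then every class in $H^2(F)$ is a sum of at most $\ell^{i+2}-1$ symbols. In particular, its index divides $\ell^{\ell^{i+2}-1}$.
\item[(b)] If $k$ is algebraically closed, then the index of every class in $H^3(F)$ divides $\ell^2$, and $H^s(F)=0$ for $s>3$.
\item[(c)] If $k$ is algebraically closed and $\ell\ge5$, then every class in $H^3(F)$ has index dividing $\ell$ and is a sum of at most $\ell^2-1$ symbols.
\end{enumerate}
\end{thm}

\begin{proof}
(a) By the Merkurjev--Suslin theorem \cite{MS}, the class is a finite sum of symbols. Applying Corollary~\ref{three_dim}(a) to their entries, with $d=\ell$, we see that the class is induced from a standard subfield $F_0$. This field is $C_{i+3}$. Matzri \cite{Matzri} has shown that over a $C_m$ field containing a primitive $\ell$-th root of unity, every Brauer class of exponent $\ell$ is a sum of at most $\ell^{m-1}-1$ symbols. This gives the first assertion. The second follows because each symbol is split by an extension of degree dividing $\ell$.

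(b) The first assertion is Proposition~\ref{top_degree} with $a=2$. The second follows from the local affine Lefschetz theorem, by passing to the limit over affine open subsets.

(c) Let $\alpha\in H^3(F)$ be non-zero. By Proposition~\ref{top_degree} with $a=1$, there exists $g\in F^\times$ such that $\alpha$ vanishes over $F(g^{1/\ell})$. So the index of $\alpha$ divides $\ell$. As a consequence of the norm residue theorem, the sequence
\[
H^2(F)\xrightarrow{\ (g)\,\cup\ }H^3(F)\longrightarrow H^3\bigl(F(g^{1/\ell})\bigr)
\]
is exact. (For fields without non-trivial extensions of degree prime to $\ell$, this is \cite[Proposition~5.2]{V1} together with \cite{V2}. The general case follows by restriction and corestriction.) Thus $\alpha=(g)\cup\beta$ for some $\beta\in H^2(F)$. By part~(a), with $i=0$, the class $\beta$ is a sum of at most $\ell^2-1$ symbols. Hence so is $\alpha$.
\end{proof}

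\end{document}
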